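# From the sphere to the regular polytopes: global branches of self-similar solutions to flows by powers of the Gauss curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study closed convex hypersurfaces in $\mathbb R^{n+1}$, $n\ge2$, that shrink self-similarly under the flow by the power $\alpha$ of the Gauss curvature. For every regular polytope $P$, we prove that a curve of such hypersurfaces bifurcates from the sphere at an explicit exponent, and that $\alpha\to0$ at both of its ends. One end converges to $P$ and the other to the dual polytope. The proof uses analytic global bifurcation in a cone, which is defined by the signs of rotational derivatives on a chamber of the symmetry group. We also show that each facet is rounded off according to its toric Kähler–Einstein potential. Finally, every sequence of symmetric solutions that converges to $P$ as $\alpha\to0$ eventually lies on the curve.

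## 1. Introduction

Firey [Fi74] proposed motion by Gauss curvature as a model for the wear of stones on a beach. More generally, one lets a convex hypersurface in $\mathbb R^{n+1}$ move with speed equal to a power $\alpha>0$ of its Gauss curvature. It shrinks self-similarly if, after a dilation, its support function $h>0$ solves

$$
h^{q}\det b=1\quad\text{on }S^n,\qquad b=b[h]:=\nabla^2h+hg>0,\qquad q=1/\alpha. \tag{1.1}
$$

Here $g$ is the round metric. Equation (1.1) is also the isotropic $L_p$ Minkowski problem with $p=1-q$. For $0<q<n+2$ the sphere is the only solution, and for $q=n+2$ the solutions are ellipsoids [BCD17].

For $n=1$, Andrews [An03] described all solutions with larger $q$. For each $k\ge3$, a branch with $k$-fold symmetry leaves the circle at $q=k^2-1$ and converges to the regular $k$-gon as $q\to\infty$. His proof analyses the period of an ordinary differential equation.

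For $n\ge2$, non-round symmetric solutions exist [An00], and for large $q$ there are solutions close to any regular polytope [DWZ25]. To our knowledge, it has remained open whether the planar picture persists, that is, whether the regular polytopes are joined to the sphere by branches of solutions.

We prove that they are, for every regular polytope in every dimension. The strategy comes from the work of Böhmer, Hilder and Jansen [BHJ25] on square and hexagonal patterns in thin films. They continue a bifurcation branch inside a cone of functions that are monotone on a chamber of the symmetry group. This rules out closed loops and forces the branch to degenerate.

### 1.1. Main results of the paper

Let $P\subset\mathbb R^{n+1}$, $n\geq 2$, be a regular polytope with centre $0$, inradius $1$ and symmetry group $W$. Let $P^*$ be its dual, rescaled to inradius $1$. Let $d$ be the second smallest degree of a basic polynomial invariant of $W$, and put

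$$q_P:=d(d+n-1)-n .$$

| $P$ | $d$ | $q_P$ |
|---|---|---|
| simplex | 3 | $2n+6$ |
| cube, cross-polytope | 4 | $3n+12$ |
| dodecahedron, icosahedron | 6 | 40 |
| 24-cell | 6 | 45 |
| 120-cell, 600-cell | 12 | 165 |

We prove the following.

- A continuous curve $(h(s),q(s))$, $s\in\mathbb R$, of $W$-invariant solutions to (1.1) passes through the sphere at $q(0)=q_P$, and $q(s)\to\infty$ as $s\to\pm\infty$; see Theorem 4.3.
- For $s\ne0$, the critical points of $h(s)$ are exactly the directions of the centres of the faces of $P$; see Remark 4.4.
- The corresponding convex bodies converge to $P$ as $s\to+\infty$ and to $P^*$ as $s\to-\infty$; see Theorem 4.5. In particular, for every $\alpha<1/40$ there are five non-congruent solutions in $\mathbb R^3$, one for each Platonic solid.
- Near a facet normal, the rescaled solutions converge to the Kähler–Einstein potential of the facet; see Theorem 5.1.
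- Every sequence of $W$-invariant solutions that converges to $P$ as $q\to\infty$ eventually lies on the curve; see Theorem 5.3.

**Global bifurcation analysis.** On the sphere, rotations take the place of the translations used in [BHJ25]. The rotational derivatives of $h$ are the components of the 2-form $x\wedge\nabla h$. They solve the linearised equation, but they are coupled along the walls of a chamber. The Coxeter diagram of a regular polytope is a path, and we show that this makes the coupling preserve a cone of 2-forms. A Perron–Frobenius theorem follows. It says that $h$ lies in the cone, up to orientation, exactly when $x\wedge\nabla\log h$ is a ground state. This spectral description is stable under perturbation, so no boundary point lemma is needed at the corners of the chamber.

**The polytope limit.** Being a ground state also gives a Poincaré inequality with constant $n+q$. As $q\to\infty$, it forces the surface area measure onto finitely many directions. Monotonicity then selects the facet normals of $P$.

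### 1.2. Related results

Andrews [An00] used the flow to obtain a non-round solution with a given irreducible symmetry, once the sphere is unstable in that symmetry class. The existence of one such solution for $q>q_P$ is therefore not new. Andrews and Rajpal [AR26] obtain solutions under weaker symmetry assumptions. Du, Wang and Zhu [DWZ25] construct solutions converging to any given regular polytope as $q\to\infty$. Bifurcation from the sphere is the subject of the preprint [NS26], and we claim no novelty for the local result in Section 3. Uniqueness for $q$ slightly above $n+2$ is proved in [LL26, Ra26].

The preservation of nodal properties along branches goes back, for lattices, to Healey and Kielhöfer [HK91]. The analytic global theory is due to Dancer and to Buffoni and Toland [BT03]. Our Perron–Frobenius argument combines two classical ideas: total positivity of tridiagonal structures [GK02], and the criterion of Beurling–Deny type for invariant convex sets [Ou96]. The linearised operator is the Hilbert–Brunn–Minkowski operator of [KM22]. Lemma 5.2 is the equality case of the Brascamp–Lieb inequality, proved by the $L^2$ method as in [CFM04].

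### 1.3. Outline of the paper

Section 2 sets up the bifurcation problem and proves the Perron–Frobenius theorem. Section 3 treats the local branch. Section 4 continues it globally and identifies its ends. Section 5 proves the asymptotics and uniqueness near the polytope. Section 6 lists open problems.

## 2. Symmetry, linearisation, and setup

### 2.1. Chambers and a cone of 2-forms

Put $N=n+1$. Choose a flag of faces of $P$, and let $e_i$, $0\le i\le n$, be the unit vector pointing to the centre of its face of dimension $n-i$. Thus $e_0$ is a facet normal and $e_n$ points to a vertex. Passing to $P^*$ reverses the order of the $e_i$.

We use the following standard facts [Co73]. The spherical simplex $T$ spanned by the $e_i$ is a fundamental domain for $W$. The reflections $\sigma_l$ in the walls $T_l$ opposite to $e_l$ generate $W$. The stabiliser of a point of $T$ is generated by those $\sigma_l$ that fix it. The inner unit normals $a_l$ of the walls satisfy

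$$
\langle a_l,a_m\rangle<0\ \text{ if }|l-m|=1,\qquad \langle a_l,a_m\rangle=0\ \text{ if }|l-m|\ge2. \tag{2.1}
$$

The group $W$ acts irreducibly on $\mathbb R^N$, and the stabiliser $W_0$ of $e_0$ acts irreducibly on $e_0^\perp$. By a theorem of Steinberg [GP00, Thm. 5.1.4], $W$ also acts irreducibly on $\Lambda:=\Lambda^2\mathbb R^N$.

For $\omega\in\Lambda$ write $\omega_{ij}=\langle\omega,a_i\wedge a_j\rangle$, and define

$$
\Gamma:=\Big\{\sum_{i<j}c_{ij}\,e_i\wedge e_j: c_{ij}\ge0\Big\}=\{\omega:\omega_{ij}\ge0\text{ for all }i<j\}.
$$

Let $\Pi_l$ be the orthogonal projection onto $a_l^\perp$. The induced map on $\Lambda$, also written $\Pi_l$, is the orthogonal projection onto the fixed space of $\sigma_l$.

**Lemma 2.1.** *We have $\Pi_l\Gamma\subset\Gamma$ for every $l$.*

*Proof.* For $i\ne l$ we have $\Pi_le_i=e_i$. For $m\ne l$ we have $\langle\Pi_le_l,a_m\rangle=-\langle e_l,a_l\rangle\langle a_l,a_m\rangle$. By (2.1), $\Pi_le_l$ is a positive combination of those of $e_{l-1},e_{l+1}$ that exist. Replacing one index of a pair $i<j$ by a neighbouring index never reverses their order. Hence $\Pi_l(e_i\wedge e_j)\in\Gamma$. ∎

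### 2.2. The bifurcation problem

Let $\mathcal X\subset C^{2,1/2}(S^n)$ and $\mathcal Y\subset C^{0,1/2}(S^n)$ consist of the $W$-invariant functions with mean zero. Let $\mathcal U$ be the set of $v\in\mathcal X$ for which $h=1+v$ satisfies $h>0$ and $b[h]>0$. Put $G(h,q)=\log\det b[h]+q\log h$ and define the analytic map

$$
\mathcal F:\mathcal U\times\mathbb R\to\mathcal Y,\qquad \mathcal F(v,q)=G(1+v,q)-\frac1{|S^n|}\int_{S^n}G(1+v,q).
$$

Its zeros are smooth by Schauder theory. Since $G(th,q)=G(h,q)+(n+q)\log t$, each zero with $q>-n$ has exactly one dilate that solves (1.1).

The cofactor tensor $\operatorname{cof}b$ is divergence free. Therefore

$$
\partial_hG(h,q)[h\varphi]=(n+q)\varphi-L_h\varphi,\qquad L_h\varphi:=-\frac{\operatorname{div}(h^2\operatorname{cof}b\,\nabla\varphi)}{h\det b}.
$$

The operator $L_h$ does not change under dilations of $h$. We let it act componentwise on

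$$
\mathcal H:=\{\Phi\in H^1(S^n;\Lambda):\Phi(wx)=w\Phi(x)\text{ for all }w\in W\}.
$$

Its eigenvalues $\lambda_1(h)\le\lambda_2(h)\le\dots$ on $\mathcal H$ are the min-max values of $E(\Phi)/\|\Phi\|^2$, where

$$
E(\Phi)=\int h^2\operatorname{cof}b\,(\nabla\Phi,\nabla\Phi),\qquad\|\Phi\|^2=\int|\Phi|^2\,h\det b .
$$

They depend continuously on $h\in C^2$. Averaging test functions over $W$ shows that eigenfunctions solve the eigenvalue equation on all of $S^n$. For smooth $h$ they are therefore smooth.

Put $\Omega[h]:=x\wedge\nabla h$. Its components are the derivatives of $h$ along infinitesimal rotations. Since $G$ commutes with rotations, every zero of $\mathcal F$ satisfies

$$
L_h\big(\Omega[h]/h\big)=(n+q)\,\Omega[h]/h,\qquad\Omega[h]/h\in\mathcal H. \tag{2.2}
$$

### 2.3. A Perron–Frobenius theorem

We call $\Phi\in\mathcal H$ *nonnegative* if $\Phi(T)\subset\Gamma$.

**Proposition 2.2.** *Let $h>0$ be smooth and $W$-invariant, with $b[h]>0$. Then $\lambda_1(h)$ is simple and has a nonnegative eigenfunction. Every nonnegative eigenfunction $\Psi\ne0$ belongs to $\lambda_1(h)$ and satisfies*

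$$
\Psi_{ij}>0\quad\text{on }T\setminus(T_i\cup T_j)\quad\text{for all }i<j. \tag{2.3}
$$

*Proof.* **Step 1: Strict positivity.** Let $\Psi\ne0$ be a nonnegative eigenfunction. By the strong maximum principle, each $\Psi_{ij}$ is either positive or identically zero in the interior of $T$. In the second case it vanishes on $S^n$ by unique continuation. Equivariance and the irreducibility of $\Lambda$ would then give $\Psi=0$. So $\Psi$ maps the interior of $T$ into the interior of $\Gamma$.

Now let $x\in T\setminus(T_i\cup T_j)$, and let $W_x$ be its stabiliser. Let $\Pi$ be the orthogonal projection onto the subspace of $\Lambda$ fixed by $W_x$. By the theorem on alternating projections, $\Pi$ is a limit of products of the $\Pi_l$ with $x\in T_l$. Hence $\Pi\Gamma\subset\Gamma$, and $\Pi$ fixes $e_i\wedge e_j$.

The function $(\Pi\Psi)_{ij}$ is thus positive in the interior of $T$. It is also $W_x$-invariant, so it is nonnegative near $x$. It solves the scalar eigenvalue equation, and the strong maximum principle gives $(\Pi\Psi)_{ij}(x)>0$. Since $\Pi\Psi(x)=\Psi(x)$, this proves (2.3).

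**Step 2: Splitting a first eigenfunction.** Restriction to $T$ identifies $\mathcal H$ with the maps in $H^1(T;\Lambda)$ whose trace on $T_l$ is fixed by $\Pi_l$ for each $l$. Let $\pi:\Lambda\to\Gamma$ be the nearest point projection. If $\Pi_l\omega=\omega$, then $\Pi_l\pi\omega$ lies in $\Gamma$ by Lemma 2.1 and is at least as close to $\omega$ as $\pi\omega$. Hence $\Pi_l\pi\omega=\pi\omega$.

For a first eigenfunction $\Phi$, the Lipschitz maps $\Phi^+=\pi\circ\Phi$ and $\Phi^-=\Phi-\Phi^+$ on $T$ therefore define elements of $\mathcal H$. They are pointwise orthogonal, and $\Phi^-$ takes values in the polar cone
$$\Gamma^\circ=\{\omega:\langle\omega,\eta\rangle\le0\text{ for all }\eta\in\Gamma\}.$$
Nearest point projections satisfy
$$\langle\pi\omega-\pi\eta,\ (\omega-\pi\omega)-(\eta-\pi\eta)\rangle\ge0.$$
So almost everywhere $\langle\partial_\tau\Phi^+,\partial_\tau\Phi^-\rangle\ge0$ for all tangent vectors $\tau$. Consequently

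$$
\lambda_1\|\Phi\|^2=E(\Phi)\ge E(\Phi^+)+E(\Phi^-)\ge\lambda_1\big(\|\Phi^+\|^2+\|\Phi^-\|^2\big)=\lambda_1\|\Phi\|^2 .
$$

Thus $\Phi^+$ is zero or a first eigenfunction. In the latter case it takes values in the interior of $\Gamma$ inside $T$, and orthogonality forces $\Phi^-=0$. We conclude that $\Phi(T)\subset\Gamma$ or $\Phi(T)\subset\Gamma^\circ$.

**Step 3: Conclusion.** The same alternative holds for $-\Phi$, and $\Gamma^\circ\cap-\Gamma^\circ=\{0\}$. Hence exactly one of $\pm\Phi$ is nonnegative. The first eigenspace minus the origin is thus disconnected, so $\lambda_1$ is simple.

If $\Phi$ is the nonnegative choice, then $-\Phi(T)\subset\Gamma^\circ$. By Step 1, $\langle\Phi,\Psi\rangle>0$ inside $T$ for every nonnegative eigenfunction $\Psi\neq0$. Such a $\Psi$ is not orthogonal to $\Phi$, so it belongs to $\lambda_1$. ∎

## 3. Local bifurcation theory

Define the closed cone

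$$
\mathcal K:=\{v\in\mathcal X:\Omega[v]\text{ is nonnegative}\}.
$$

Let $I_0=|x|^2,I_1,\dots,I_n$ be basic invariants of $W$, ordered by degree, so that $\deg I_1=d$. The invariant $I_1$ is not divisible by $|x|^2$. Its harmonic part therefore restricts to a nonzero invariant spherical harmonic $Y$ of degree $d$.

**Lemma 3.1.** *We have $\lambda_1(1)=n+q_P$, and we may choose the sign of $Y$ so that $Y\in\mathcal K$. The kernel of $\Delta+n+q_P$ in $\mathcal X$ is spanned by $Y$. If $v\in\mathcal K\setminus\{0\}$ solves $(\Delta+n+q)v=0$, then $q=q_P$ and $v$ is a positive multiple of $Y$.*

*Proof.* We have $L_1=-\Delta$. Its eigenfunctions in $\mathcal H$ are restrictions of equivariant 2-forms with homogeneous harmonic coefficients. By Solomon's theorem [So63], every equivariant polynomial 2-form is a combination of the $dI_i\wedge dI_j$ with invariant polynomial coefficients. Its degree is therefore at least $1+(d-1)=d$. The form $\Omega[Y]$ attains this bound, so $\lambda_1(1)=d(d+n-1)=n+q_P$.

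The map $v\mapsto\Omega[v]$ is injective on $\mathcal X$ and commutes with $\Delta$. The remaining claims follow from Proposition 2.2. ∎

**Theorem 3.2 (Local bifurcation).** *Near $(0,q_P)$, the zeros of $\mathcal F$ with $v\neq0$ lie on an analytic curve $(v(s),q(s))$ with $v(s)=sY+O(s^2)$ and $q(0)=q_P$. For small $s>0$ we have $v(s)\in\mathcal K$ and $v(-s)\in-\mathcal K$.*

*Proof.* We have $\mathcal F(0,q)=0$ and $\partial_v\mathcal F(0,q)=\Delta+n+q$. At $q_P$ the kernel is spanned by $Y$, and the range is the $L^2$-orthogonal complement of $Y$. Since $\partial_q\partial_v\mathcal F(0,q_P)Y=Y$, the Crandall–Rabinowitz theorem gives the curve.

For small $s\ne0$, the number $n+q(s)$ is an eigenvalue by (2.2). It is smaller than $\lambda_2(1+v(s))$ by continuity, because $n+q_P<\lambda_2(1)$. So it is the first eigenvalue, and $v(s)\in\mathcal K\cup-\mathcal K$ by Proposition 2.2. Evaluating $\Omega[v(s)]/s\to\Omega[Y]$ at an interior point of $T$ determines the sign. ∎

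## 4. Global bifurcation theory

### 4.1. Existence of a global bifurcation branch

The John ellipsoid of a $W$-invariant convex body is a ball centred at $0$. Its support function therefore satisfies $\max h\le N\min h$. For $h=1+v$ with $v\in\mathcal U$, this gives

$$
1/N\le h\le N,\qquad|\nabla h|\le N. \tag{4.1}
$$

The same bounds hold for $W$-invariant solutions of (1.1) with $q>0$. Indeed, evaluating the equation at the extrema of $h$ gives $\min h\le1\le\max h$.

Let $\mathcal S$ be the zero set of $\mathcal F$.

**Lemma 4.1.** *For every $j$, the set $\mathcal S\cap\{|q|\le j\}$ is compact.*

*Proof.* A zero satisfies $\det b=ch^{-q}$ for some constant $c$. The integral of $\det b$ is the surface area of the body, which is bounded above and below by (4.1). So $c$ and $\det b$ are bounded above and away from zero.

We now use the classical second derivative estimate for the Minkowski problem [CY76]. The identity $\Delta b=\nabla^2\operatorname{tr}b+nb-(\operatorname{tr}b)g$ and the concavity of $\log\det$ give

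$$
-q\,\Delta\log h\le b^{ik}\nabla_i\nabla_k\operatorname{tr}b+n^2-\operatorname{tr}b\,\operatorname{tr}b^{-1}.
$$

At a maximum of $\operatorname{tr}b$ it follows that $\operatorname{tr}b\,\operatorname{tr}b^{-1}\le C(1+\operatorname{tr}b)$. Since $(\operatorname{tr}b^{-1})^{n-1}\ge\operatorname{tr}b/\det b$, the trace is bounded. Hence $C^{-1}g\le b\le Cg$. The Evans–Krylov and Schauder estimates now bound $h$ in $C^4$. ∎

We use global bifurcation in cones in the following form.

**Theorem 4.2** ([BT03, Thms. 9.1.1 and 9.2.2]; see also [CSV16, Thm. 6]). *Let $\mathcal F:\mathcal U\times\mathbb R\to\mathcal Y$ be analytic with $\mathcal F(0,q)=0$, and let $\partial_v\mathcal F$ be Fredholm of index zero on its zero set $\mathcal S$. Suppose that each set $\mathcal S\cap\{|q|\le j\}$ is compact. Suppose that the Crandall–Rabinowitz hypotheses hold at $(0,q_0)$ with kernel element $Y$, and that $q$ is not constant on the local branch. Let $\mathcal K$ be a closed cone such that:*

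*(a) the local branch lies in $\mathcal K\times\mathbb R$ for small $s>0$;*

*(b) if $0\ne v\in\mathcal K\cap\ker\partial_v\mathcal F(0,q)$, then $q=q_0$ and $v$ is a positive multiple of $Y$;*

*(c) the zeros with $v\in\mathcal K\setminus\{0\}$ form an open subset of $\mathcal S$.*

*Then the half $s\geq0$ of the local branch extends to a continuous curve in $\mathcal S$, defined for all $s\geq0$ and admitting local analytic reparametrisations. It satisfies $v(s)\in\mathcal K\setminus\{0\}$ for $s>0$, and $|q(s)|\to\infty$ as $s\to\infty$.*

In the cited results, (a)–(c) exclude a closed loop, so the curve leaves every compact subset of $\mathcal S$. Under our compactness hypothesis this means $|q(s)|\to\infty$.

We call a non-constant $W$-invariant solution of (1.1) *$P$-monotone* if $\Omega[h]$ is nonnegative. Reversing the order of the $e_i$ replaces $\Gamma$ by $-\Gamma$. So $h$ is $P^*$-monotone if $-\Omega[h]$ is nonnegative.

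**Theorem 4.3.** *There is a continuous curve $(h(s),q(s))$, $s\in\mathbb R$, of $W$-invariant solutions to (1.1), admitting local analytic reparametrisations, such that:*

*(i) $h(0)=1$ and $q(0)=q_P$;*

*(ii) $h(s)$ is $P$-monotone for $s>0$ and $P^*$-monotone for $s<0$;*

*(iii) $q(s)>n+2$ for all $s$, and $q(s)\to\infty$ as $s\to\pm\infty$.*

*Proof.* We apply Theorem 4.2 to $(\mathcal K,Y)$ and to $(-\mathcal K,-Y)$.

The linearisation of $G$ is a scalar elliptic operator of index zero on invariant functions. Imposing mean zero on both the domain and the target preserves the index. Compactness is Lemma 4.1. Conditions (a) and (b) follow from Theorem 3.2 and Lemma 3.1. If $q$ happens to be constant on the local branch, we use $q+\int vY$ as the parameter instead. By (4.1), this affects none of the other hypotheses.

For (c), take a zero with $v\in\mathcal K\setminus\{0\}$. By (2.2) and Proposition 2.2, we have $n+q=\lambda_1(h)<\lambda_2(h)$. At nearby zeros, $n+q$ is still an eigenvalue below $\lambda_2$, so $v\in\mathcal K\cup-\mathcal K$. By (2.3), evaluation at an interior point of $T$ shows that the sign does not change.

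We obtain two curves with $v(s)\neq0$ for $s\neq0$ and $|q(s)|\to\infty$. At $q=n+2$ every solution is an ellipsoid [BCD17], and a $W$-invariant ellipsoid is a ball. Since $q_P>n+2$, both curves stay in $\{q>n+2\}$. We join them at $s=0$ and dilate each $1+v(s)$ to a solution of (1.1). ∎

**Remark 4.4 (Nodal property).** Let $h$ be $P$-monotone. A point of $T$ other than a vertex misses at least two walls, so $\nabla h\ne0$ there by (2.3). At the vertices, $\nabla h=0$ by symmetry. On the open arc from $e_i$ to $e_j$, $i<j$, symmetry makes $\nabla h$ tangent to the arc. Then (2.3) shows that $h$ is strictly increasing along it. In particular, the set of minimum points of $h$ is $We_0$, the set of facet normals of $P$.

### 4.2. Convergence to the polytope

**Theorem 4.5.** *Let $h_k$ be $P$-monotone solutions with exponents $q_k\to\infty$. Then the corresponding bodies $K_k$ converge to $P$ in the Hausdorff metric. In particular, the curve of Theorem 4.3 converges to $P$ as $s\to+\infty$ and to $P^*$ as $s\to-\infty$.*

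*Proof.* By (4.1), a subsequence converges to a $W$-invariant convex body $K$. The surface area measures $dS_k=\det b[h_k]\,dx=h_k^{-q_k}dx$ then converge weakly to $S_K$; see [Sc14] for this and the other facts on convex bodies used below. Their total masses are bounded, so $h_K\ge1$ everywhere. On the open set $\{h_K>1\}$ the densities tend to zero locally uniformly. Hence $h_K=1$ on $\operatorname{supp}S_K$.

**Step 1: $K$ is a polytope.** By Proposition 2.2, $\lambda_1(h_k)=n+q_k$. Using $\Omega[Y]$ as a test function and (4.1), we get

$$
(n+q_k)\int|\Omega[Y]|^2\,dS_k\le C\int\operatorname{tr}\operatorname{cof}b[h_k]\le C .
$$

The last integral is bounded because it is a multiple of an intrinsic volume of $K_k$, and intrinsic volumes are monotone under inclusion. Thus $S_K$ is supported in the zero set of $\Omega[Y]$. By (2.3) with $h=1$, this is the finite set $We_0\cup\dots\cup We_n$. Hence $K$ is a polytope whose facet normals lie in this set and whose facets have distance $1$ from the origin.

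**Step 2: The facet normals.** Suppose that $e_i$ is a facet normal of $K$ for some $i\ge1$. By Remark 4.4, $h_K$ is nondecreasing along the arc from $e_0$ to $e_i$. Since $h_K\geq1$ and $h_K(e_i)=1$, it equals $1$ on this arc. But the support function of a polytope is piecewise linear, so it cannot equal a positive constant on an arc of a great circle.

The set of facet normals is therefore $We_0$, and $K=P$. As the limit does not depend on the subsequence, the whole sequence converges. ∎

**Corollary 4.6.** *For every $q>q_P$, equation (1.1) has a $P$-monotone and a $P^*$-monotone solution. They are not congruent unless $P$ is self-dual. For $n=2$ and $q>40$, the five Platonic solids give five pairwise non-congruent solutions.*

*Proof.* Existence follows from Theorem 4.3. All these bodies have centroid $0$, so a congruence preserves the number of minimum points of $h$. By Remark 4.4, this is the number of facets of the polytope. It distinguishes the polytopes in question. ∎

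## 5. The branch near the polytope

In this section $q\to\infty$ along a sequence, whose index we suppress. We consider $W$-invariant solutions $h$ of (1.1) whose bodies $K$ converge to $P$. Monotonicity is not assumed. The constants $c,C>0$ do not depend on $q$.

### 5.1. The profile of a facet

Write $e=e_0$, identify $e^\perp$ with $\mathbb R^n$, and let $e+Q$ be the facet of $P$ with normal $e$. We extend $h$ homogeneously of degree one and put

$$H(y)=h(e+y),\qquad t=H(0).$$

Since $Q$ has barycentre $0$, there is a smooth convex function $\psi$ on $\mathbb R^n$ with

$$
\det D^2\psi=e^{-\psi},\qquad\nabla\psi(\mathbb R^n)=\operatorname{int}Q,
$$

by [WZ04, BB13]. Up to translation, it is the only finite convex function whose gradient pushes $e^{-\psi}d\xi$ forward to Lebesgue measure on $Q$ [CK15, Thm. 2]. We place its minimum at $0$ and call it the Kähler–Einstein potential of $Q$.

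**Theorem 5.1.** *As $q\to\infty$,*

$$
\psi_q(\xi):=q\big(H(\xi/q)-1\big)+n\log q\ \longrightarrow\ \psi(\xi)\quad\text{in }C^\infty_{\rm loc}(\mathbb R^n).
$$

*Moreover,*

$$
t=1-\frac{n\log q-\psi(0)}q+o(1/q),\qquad(t-C/q)P\subset K\subset tP. \tag{5.1}
$$

*Proof.* In the coordinate $y$, equation (1.1) reads

$$
\det D^2H=(1+|y|^2)^{(q-n-2)/2}H^{-q}=:e^{-V}. \tag{5.2}
$$

Put $d\mu=e^{-V}dy$ and $z=\nabla H(y)$. The point $z$ is the projection to $e^\perp$ of the boundary point of $K$ with normal direction $e+y$, so it is bounded. By symmetry and convexity, $0\le H(y)-t\le y\cdot z$.

**Step 1: Linear growth.** Let $\delta>0$ be small. Let $\chi$ be a radially nonincreasing cutoff function that equals $1$ on $B_\delta$ and is supported in $B_{2\delta}$. Weak convergence of surface area measures shows that $\mu(B_\delta)$ and $\int\chi\,d\mu$ tend to $|Q|$. The map $\nabla H$ pushes $\mu$ forward to Lebesgue measure on its image. Hence $\int\chi|z|\,d\mu\ge c$ for large $q$. In this step the constants do not depend on $\delta$.

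Put $J=\int\chi\,y\cdot z\,d\mu$. On $B_{2\delta}$ we have $H\le2$, and so $y\cdot\nabla V\ge q(y\cdot z/2-|y|^2)$. Integrating $\operatorname{div}(\chi ye^{-V})$ over $\mathbb R^n$ gives

$$
J\le C/q+4\delta\int\chi|y|\,d\mu. \tag{5.3}
$$

Since $W_0$ acts irreducibly, $\max_{w\in W_0}y\cdot wz'\ge c|y||z'|$ for all $y,z'$. Take $z'=\nabla H(y')$ and compare $H$ with its tangent plane at $wy'$. This gives

$$H(y)-t\ge c|y||z'|-y'\cdot z'.$$

Integration in $y'$ against $\chi\,d\mu$ yields $H(y)-t\ge c|y|-CJ$. A second integration, in $y$, yields $\int\chi|y|\,d\mu\le CJ$. For a fixed small $\delta$, (5.3) now implies $J\le C/q$. Therefore

$$
H(y)\ge t+c|y|-C/q\qquad\text{for all }y.
$$

**Step 2: The limit profile.** The convex functions $u(\xi)=q(H(\xi/q)/t-1)$ satisfy $c|\xi|-C\le u\le C|\xi|$. They solve

$$
\det D^2u=c_q\Big(1+\frac{|\xi|^2}{q^2}\Big)^{(q-n-2)/2}\Big(1+\frac uq\Big)^{-q},\qquad c_q=q^{-n}t^{-q-n}.
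$$

After decreasing $\delta$, the right-hand side is at most $Cc_qe^{-c|\xi|}$ on $B_{\delta q}$. Its integral over that ball is $t^{-n}\mu(B_\delta)$, which tends to $|Q|$.

Along a subsequence, $u\to u_\infty$ locally uniformly. Dominated convergence gives $c_q\to c_\infty:=|Q|/\int e^{-u_\infty}$. Hence $\psi_\infty=u_\infty-\log c_\infty$ is an Alexandrov solution of $\det D^2\psi_\infty=e^{-\psi_\infty}$ with total mass $|Q|$.

Boundary points of $K$ whose normals tend to $e$ accumulate in the facet $e+Q$. So $\nabla\psi_\infty$ takes values in $Q$, and it pushes $e^{-\psi_\infty}d\xi$ forward to Lebesgue measure on $Q$. Its minimum is at $0$, and thus $\psi_\infty=\psi$.

It follows that the whole sequence converges and that $\log c_q\to-\psi(0)$. This gives the expansion of $t$ and the locally uniform convergence $\psi_q\to\psi$. Caffarelli's interior estimates [Ca90] on sublevel sets, followed by Schauder estimates, give smooth convergence.

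**Step 3: The inclusions.** We have $K\subset tP$ because $h=t$ on $We$.

For the other inclusion, let $\gamma(\zeta)$ be the gauge function of $K$ at $e+\zeta$, for $\zeta\in Q$. If a boundary point of $K$ lies in the interior of a chamber, its normal lies in the closure of that chamber, since the mirror images of the point belong to $K$. The cone over $e+Q$ is a union of chambers. The normal corresponding to $\zeta$ therefore has direction $e+y$ with $y\in Q$, and $\nabla\gamma(\zeta)=y/H(y)$.

Radial projection from $e+Q$ to $\partial K$ is uniformly bi-Lipschitz onto its image. Hence

$$
\int_Q|\nabla\gamma|^{n+1}d\zeta\le C\int_Q|y|^{n+1}d\mu\le Cq^{-n-1}.
$$

For the last inequality we use the exponential bound of Step 2 on $B_\delta$. On the directions $e+y$ with $y\in Q\setminus B_\delta$, we use that $h\ge1+c$ on the sphere, because $h_P>1$ away from $We$. Morrey's inequality now gives $|\gamma-1/t|\le C/q$ on $Q$. By symmetry, $(t-C/q)P\subset K$. ∎

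For the cube, $\psi(\xi)=\sum_i\log\big(2\cosh^2(\xi_i/2)\big)$. In this case (5.1) reads $t=1-n\alpha\log\frac1{2\alpha}+o(\alpha)$.

### 5.2. Uniqueness

We write $(\psi^{ij})=(D^2\psi)^{-1}$.

**Lemma 5.2.** *Every bounded, smooth, $W_0$-invariant solution of $\psi^{ij}f_{ij}+f=0$ on $\mathbb R^n$ vanishes.*

*Proof.* Put $d\nu=e^{-\psi}d\xi$ and $\mathcal E(f)=\int\psi^{ij}f_if_j\,d\nu$. The matrix $e^{-\psi}\psi^{ij}$ is the cofactor matrix of $D^2\psi$, so it is divergence free. For $\chi_R=(1-(\psi-\psi(0))/R)_+$, integration by parts gives
$$\mathcal E(\chi_R)=\frac nR\int\chi_R\,d\nu\to0\qquad\text{as }R\to\infty.$$
Testing the equation with $\chi_R^2f$, and then with $\chi_R$, we obtain

$$
\mathcal E(f)\le\int f^2\,d\nu,\qquad\int f\,d\nu=0 .
$$

Let $A=\Delta-\nabla\psi\cdot\nabla$ and $X=(D^2\psi)^{-1}\nabla f$. For $\varphi\in C_c^\infty$, Bochner's formula gives

$$
\int(f+A\varphi)^2d\nu=\int f^2d\nu-\mathcal E(f)+\int D^2\psi(\nabla\varphi-X,\nabla\varphi-X)\,d\nu+\int|D^2\varphi|^2d\nu .
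$$

A function in $L^2(\nu)$ that is orthogonal to all $A\varphi$ is $A$-harmonic. It is then constant, by the Caccioppoli inequality with Euclidean cutoff functions. Since $f$ has mean zero, the left-hand side can be made arbitrarily small.

We obtain functions $\varphi_k$ with $\nabla\varphi_k\to X$ and $D^2\varphi_k\to0$ in $L^2_{\rm loc}$. So $X$ is constant. It is fixed by $W_0$, hence zero. Thus $f$ is constant with mean zero. ∎

**Theorem 5.3.** *Let $h$ and $h'$ be two sequences of $W$-invariant solutions with the same exponents $q\to\infty$, whose bodies converge to $P$. Then $h=h'$ for all large $q$. In particular, both eventually lie on the curve of Theorem 4.3, and the $P$-monotone solution is unique for large $q$.*

*Proof.* Suppose that $h\ne h'$ along a subsequence. Exchanging them if necessary, we may assume that

$$M:=\max(h'/h)-1\ge\max(h/h')-1 .$$

Then $M>0$ and $|h'/h-1|\le M$. By (5.1), $qM\le C$.

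**Step 1: Near the facet normals.** Put $f_q(\xi)=(H'-H)(\xi/q)/M$. Take logarithms in (5.2) for $H$ and $H'$, and subtract. This gives a linear equation $a_q^{ij}(f_q)_{ij}+\beta_qf_q=0$. By Theorem 5.1, $a_q^{ij}\to\psi^{ij}$ and $\beta_q\to1$ in $C^1_{\rm loc}$.

Since $|f_q|\le H(\xi/q)\to1$, every subsequence has a limit that satisfies the hypotheses of Lemma 5.2. Hence, for every fixed $R$,

$$
|h'/h-1|=o(M)\quad\text{on }\{\operatorname{dist}(\cdot,We)\le R/q\}. \tag{5.4}
$$

**Step 2: A barrier.** Let $\tilde h$ be a $P$-monotone solution with exponent $q/2$. It exists by Corollary 4.6, and its bodies converge to $P$ by Theorem 4.5. Put $\tilde t=\tilde h(e)$ and $\hat h=(t/\tilde t)\tilde h$.

By (5.1), there is a constant $C_0\geq qM$ with $|\hat h-h'|\le C_0h/q$. Also, $t^q$ and $\tilde t^{q/2}$ are both comparable to $q^{-n}$. Using the inclusions in (5.1), we find

$$
\Theta^n:=\frac{\det b[\hat h]}{\det b[h]}=\Big(\frac t{\tilde t}\Big)^n\tilde h^{-q/2}h^q\ge c\,h_P^{q/2}\ge c\exp\big(cq\operatorname{dist}(\cdot,We)\big). \tag{5.5}
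$$

The last inequality holds because $h_P\ge1+c\operatorname{dist}(\cdot,We)$ on $S^n$.

**Step 3: Comparison.** Put $\varepsilon=qM/(4C_0)\le1/4$ and $h_\varepsilon=(1-\varepsilon)h'+\varepsilon\hat h$. Then $|h_\varepsilon-h'|\le Mh/4$. Let $h_\varepsilon/h$ attain its maximum $m$ at $x_0$. We have

$$
1+\tfrac34M\le m\le1+\tfrac54M,\qquad h'(x_0)/h(x_0)\ge1+\tfrac12M. \tag{5.6}
$$

At $x_0$ we also have $b[h_\varepsilon]\le m\,b[h]$. The concavity of $\det^{1/n}$ and equation (1.1) give, at that point,

$$
m\ge(1-\varepsilon)(h'/h)^{-q/n}+\varepsilon\Theta\ge(1-\varepsilon)(1-qM/n)+\varepsilon\Theta .
$$

Thus $\varepsilon\Theta(x_0)\le\frac54M+\varepsilon+qM/n$, and so $\Theta(x_0)\le C$. By (5.5), $x_0$ lies within distance $R/q$ of $We$ for some fixed $R$. Now (5.4) contradicts (5.6).

The last assertions of the theorem follow from Theorems 4.3 and 4.5. ∎

## 6. Discussion

We have joined every regular polytope to its dual by a curve of self-similar solutions through the sphere, and described the curve near its ends. Several questions remain.

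**Intermediate exponents.** We do not prove that $q(s)$ is monotone on either half of the curve, and folds may occur. Uniqueness of $P$-monotone solutions is established only for large $q$. Unlike [An03], our results do not classify all solutions.

**Other polytopes.** Lemma 2.1 fails, for every ordering of the vertices, when the Coxeter diagram has a branch point. The groups of types $D$ and $E$ therefore need a different cone. Even for the group of the cube, we do not know whether a branch from the sphere reaches the rhombic dodecahedron, whose facet normals form the orbit $We_1$.

**Other equations.** Proposition 2.2 holds with the same proof for any $W$-invariant scalar elliptic operator in divergence form with smooth coefficients. It should therefore be useful for other rotation-invariant problems, such as the isotropic $L_p$ dual Minkowski problem. We have not carried this out here.
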